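\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\Lv}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\Co}{\mathscr C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Rea}{Re}

\title[Bergman kernel asymptotics at points of finite type]
{Bergman Kernel Asymptotics for Semipositive Line Bundles at Arbitrary Points of Finite Type}
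\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a semipositive Hermitian line bundle over a compact complex manifold, and let $p$ be any point of finite type in the sense of D'Angelo. We prove that the Bergman kernel of $L^k$ satisfies $B_k(p,p)\sim c\,k^a(\log k)^{-b}$ with $c>0$. The rational number $a$ and the integer $b$ are read off from a log resolution of the local weight. No homogeneity, symmetry or sign condition is imposed on the weight. We also show that $p$ always lies in the ample locus, that the kernel localizes near $p$, and that it has a full asymptotic expansion whenever $p$ has a quasihomogeneous model of finite type.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$, and let $(L,h)$ be a holomorphic line bundle with a smooth Hermitian metric. If the curvature is positive, the Bergman kernel $B_k$ of $L^k$ has on the diagonal an expansion in powers of $k$ that starts with $k^n$ \cite{Ti,Ca99,Ze}. If it is only semipositive, Hsiao and Marinescu \cite{HM} recovered this expansion at the points of the ample locus where the curvature is nondegenerate.

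At degenerate points, the known results concern special weights. Cho, Kamimoto and Nose \cite{CKN} treated torus-invariant quasihomogeneous models, and Marinescu and Savale \cite{MS} treated Riemann surfaces; see also \cite{HS}. The work closest to ours is that of Chiang \cite{Ch}. He considers points of \emph{good finite type}, where a weighted truncation of the weight is a sum of homogeneous one-variable polynomials $P_j(z_j,\bar z_j)$ and a plurisubharmonic polynomial made of mixed terms. Assuming that the point lies in the ample locus, he proves localization and, for quasihomogeneous models, a full expansion. For other models he reduces $B_k(p,p)$ to a model kernel, which he evaluates in torus-invariant cases.

The situation for pseudoconvex domains is similar. The leading term of the Bergman kernel is known at h-extendible points \cite{BSY}, and Herbort \cite{He} discovered that logarithms can occur at other points. For the domains $\{\Rea z_0>\vp(z)\}$, Kamimoto \cite{Ka} obtained an expansion when $\vp$ is torus-invariant. Chen and Lee \cite{CL} obtained estimates in terms of the complex singularity exponent when $\vp=\sum|f_j|^2$. A general weight changes sign, and the usual remedy, bumping to the exact order, is available only for special classes; see \cite{BS}.

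In this paper, we determine the leading term at every point of finite type. We first show that a plurisubharmonic weight can be resolved like an ideal. After rescaling, the relevant volume concentrates on long necks, each the product of a complex torus and a cone over a stratum of the resolution. The Bochner formula then shows that the necks can be treated independently, and bumping is needed only on the cones.

\subsection{Setting and main results}
Assume that $\mathrm i\Theta_h(L)\geq0$. Fix coordinates $z$ centered at $p\in X$ and a frame with $|e_L|^2_h=e^{-\vp}$ and $\vp(0)=0$. (Our $\vp$ is twice that of \cite{Ch}.) We write $B_k(x,y)$ in the unit frame $e_L^k/|e_L^k|$.

\begin{definition}
The point $p$ is of \textbf{finite type} if there is $T>0$ such that $\ord_0\Delta(\vp\circ\gamma)\leq T\ord_0\gamma$ for every nonconstant holomorphic germ $\gamma:(\C,0)\to(\C^n,0)$.
\end{definition}

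Equivalently, the hypersurface $\{|z_0|^2e^{\vp}=1\}$ has finite D'Angelo type over $p$. This condition is open \cite{DA}.

Let $\vp^\circ$ be the Taylor series of $\vp$ with the pure terms $z^\alpha,\bar z^\alpha$ removed. For a prime divisor $F$ over $0$, let $2m(F)$ be the vanishing order of $\vp^\circ$ along $F$, and let $A(F)$ be the log discrepancy. By a \emph{log resolution} we mean a projective birational morphism $\pi:Y\to\C^n$, with $Y$ smooth, and a simple normal crossing divisor $E=\sum E_j$ which contains the exceptional locus and such that $\pi^{-1}(0)$ is a union of components of $E$. Set $A_j=1+\ord_{E_j}(\det d\pi)$. Set $m_j=m(E_j)$ if $\pi(E_j)=\{0\}$, and $m_j=0$ otherwise.

We call the resolution \emph{adapted} if, at every $y\in\pi^{-1}(0)$, the order of $\vp^\circ\circ\pi$ is exactly $\sum_{E_j\ni y}2m_j$. Adapted resolutions exist at points of finite type (Proposition~\ref{res}). Choose one and put
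\[
a=\min_{m_j>0}\frac{A_j}{m_j}=\inf_F\frac{A(F)}{m(F)},\qquad
b+1=\max_{y\in\pi^{-1}(0)}\#\{j:\ y\in E_j,\ A_j=a\,m_j\}.
\]

\begin{theorem}\label{main}
Let $p$ be a point of finite type. Then $L$ is big, $p\in\Amp(L)$, and the following hold.

\smallskip\noindent\textbf{(a) Localization and off-diagonal decay.} There are $\varepsilon_0>0$ and a neighborhood $U$ of $p$ such that $B_k(x,y)=O(k^{-\infty})$, with all derivatives, for $x\in U$ and $\operatorname{dist}(x,y)\geq k^{-\varepsilon_0}$. Near $(p,p)$, $B_k$ agrees with the Bergman kernel of a small coordinate ball up to $O(k^{-\infty})$, with all derivatives.

\smallskip\noindent\textbf{(b) Leading asymptotics.} There is $c>0$, depending only on the volume form and on a finite jet of $h$ at $p$, such that
\[
B_k(p,p)=\bigl(c+o(1)\bigr)\frac{k^{a}}{(\log k)^{b}} .
\]

\smallskip\noindent\textbf{(c) Asymptotic expansion.} Give $z_j,\bar z_j$ rational weights $\lambda_j>0$ with common denominator $q$. Assume that the Taylor series of $\vp$ is $P$ plus terms of weight $>1$, where $P$ has weight $1$ and is of finite type at $0$. Let $S_kz=(k^{-\lambda_j}z_j)_j$. Then
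\[
B_k(S_kz,S_kw)\sim k^{2\sum\lambda_j}\sum_{j\geq0}k^{-j/q}\Psi_j(z,w)
\]
locally uniformly in the $\mathscr C^\infty$-topology. Here $\Psi_0$ is the Bergman kernel of $\C^n$ for the weight $P$ and the volume form frozen at $p$, and $\Psi_0(0,0)>0$. Moreover, for each $\delta>0$, we have $B_k(S_kz,y)=O(k^{-\infty})$ with all derivatives, for bounded $z$ and $y\notin S_k\{|w|<k^\delta\}$.
\end{theorem}

The constant $c$ is given by \eqref{const}, in terms of weighted Bergman projections on finitely many cones. Outside case (c) we obtain only the leading term, with no rate of convergence and no uniformity in $p$. We do not know whether there is always a complete expansion.

\begin{remark}
Points of good finite type are of finite type. Indeed, let $\mu=\min_j\deg P_j\cdot\ord\gamma_j$. The function $\Delta\sum P_j\circ\gamma_j\geq0$ vanishes to order exactly $\mu-2$. The mixed part contributes a nonnegative term to $\Delta(\vp\circ\gamma)$, and the remainder contributes $O(|s|^{\mu-1})$. Hence the ample locus hypothesis in \cite[Theorem~1.2]{Ch} is automatic, and (c) covers the quasihomogeneous points of that theorem.
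\end{remark}

\subsection{Applications}
If $\vp=\psi\circ f$ with $\psi$ strictly plurisubharmonic and $f$ locally finite, then $p$ is of finite type and $m(F)=\ord_F(f^*\mathfrak m_{f(p)})$. Theorem~\ref{main} therefore gives the following result, with no restriction on the corank.

\begin{corollary}
Let $(L,h)$ be the pullback of a positive line bundle by a holomorphic map $f$ which is locally finite at $p$. Then $B_k(p,p)\sim c\,k^a(\log k)^{-b}$, where $a$ is the log canonical threshold of $f^*\mathfrak m_{f(p)}$ at $p$ and $b+1$ is its multiplicity.
\end{corollary}

Our proof of (b) applies to the kernel $K_k$ of $L^2(\Omega,e^{-k\vp}dV)$, where $\Omega$ is a small ball and $k$ is real. The Bergman kernel of $D=\{(z_0,z)\in\C\times\Omega:\Rea z_0>\vp(z)\}$ on the diagonal at $(\delta,0)$ equals $\frac1{4\pi}\int_0^\infty e^{-k\delta}K_k(0,0)\,k\,dk$ \cite{Ha}. This gives a second consequence.

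\begin{corollary}
If $\vp$ is smooth, plurisubharmonic and of finite type at $0$, then $K_D(\delta,0)\sim c'\,\delta^{-2-a}|\log\delta|^{-b}$ as $\delta\downarrow0$, with $c'>0$.
\end{corollary}

\begin{example}
Let $P(u)=|u|^8+\frac{15}7|u|^2\Rea u^6$ be the Kohn--Nirenberg polynomial, and let $\vp=P(f)+|z_1|^{2M}+|z_2|^{2M}$ with $M$ large. This weight changes sign. For $f=z_1z_2$ the kernel is asymptotic to a multiple of $k^{1/4}/\log k$, and for $f=z_1^2-z_2^3$ to a multiple of $k^{5/24}$.
\end{example}

\subsection*{Organization of the paper}
Section~\ref{s2} proves (a). Section~\ref{s3} resolves the weight, and Section~\ref{s4} studies the model cones. Sections~\ref{s5} and~\ref{s6} prove (b) and (c). We write $\Lv_\psi$ for the Levi form of $\psi$, identify real $(1,1)$-forms with Hermitian forms, and abbreviate plurisubharmonic to psh. For a holomorphic form $\Xi$ of top degree, $|\Xi|^2$ is the associated measure, with $|dz|^2=dV$.

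\section{Localization: Proof of Theorem \ref{main}(a)}\label{s2}

We use the following gluing procedure. Suppose that $\psi$ is psh, and that $|\Lambda_i|\leq C_0$ and $\Lv_{\psi+\Lambda_i}\geq\kappa^2$ on finitely many open sets $U_i$, with $\kappa$ large. Add to $\Lambda_i$ a fixed smooth function equal to $C_0+1$ on $U_i'\Subset U_i$ and less than $-C_0$ near $\partial U_i$. Let $\Lambda$ be the maximum of these functions and of $0$. Then $\Lambda$ is bounded and supported in $\bigcup U_i$, $\psi+\Lambda$ is psh, and $\Lv_{\psi+\Lambda}\geq\kappa^2/2$ on $\bigcup U_i'$.

\begin{lemma}\label{catlin}
Let $\vp$ be smooth, psh and of finite type at each point of a compact set. There are $\varepsilon>0$ and uniformly bounded functions $\Lambda_k$ such that $\Lv_{k\vp+\Lambda_k}\geq k^{2\varepsilon}$ on a fixed neighborhood of this set, for all large real $k$.
\end{lemma}
\begin{proof}
Catlin \cite[Theorem~9.2]{Ca87} proved the following. Near a boundary point of finite type of a smooth pseudoconvex domain $\{r<0\}$, there are functions bounded by $1$ whose Levi form is at least $\delta^{-2\varepsilon}$ on $\{-\delta<r<0\}$. Apply this to $r=s+\vp(z)$, where $s=\log|z_0|^2$. Gluing and averaging over rotations of $z_0$, we obtain such a function $\Lambda(s,z)$, bounded by some $C_0$, over a neighborhood of the compact set. Take $\delta=8C_0/k$ and
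\[
\psi(z)=\inf\{\Lambda(s,z)-ks:\ -\delta<s+\vp(z)<0\}.
\]
Then $|\psi-k\vp|\leq C_0$, and only the values with $s+\vp>-\delta/2$ matter. Locally we may therefore replace the lower constraint on $s$ by a constant one, which makes the domain pseudoconvex. Kiselman's minimum principle \cite{Ki} gives $\Lv_\psi\gtrsim k^{2\varepsilon}$. Take $\Lambda_k=\psi-k\vp$ and decrease $\varepsilon$.
\end{proof}

By gluing, $c_1(L)$ contains a positive current with bounded potential which is strictly positive near $p$. Hence $\int_Vc_1(L)^{\dim V}>0$ for every positive-dimensional irreducible subvariety $V\ni p$. So the semipositive bundle $L$ is big and $X$ is Moishezon. By \cite[Theorem~1.1]{CT}, the complement of $\Amp(L)$ is the union of the subvarieties on which this integral vanishes. Thus $p\in\Amp(L)$: there is a singular metric $h_0\geq h$ on $L$, smooth near $p$, whose curvature is a K\"ahler current.

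In the next lemma, $\Pi$ is a Bergman projection of one of two kinds. Either it is that of $L^k$ on $X$, and $\psi=k\vp$; or it is that of a pseudoconvex domain in $\C^n$, for a measure uniformly comparable to a multiple of $e^{-\psi}dV$ with $\psi$ psh. The chart may depend on $k$. On $X$, it lies in a fixed small neighborhood of $p$.

\begin{lemma}\label{loc}
Suppose that, in a chart $\{|z|<3\}$, we have $\Lv_{\psi+\Lambda}\geq\kappa^2$ on $\{\frac12<|z|<3\}$, with $|\Lambda|\leq C_0$ and $\kappa$ large. Let $\one_r$ be the indicator function of $\{|z|<r\}$.
\begin{enumerate}
\item[(i)] We have $\|(1-\one_{3/2})\Pi\one_1\|\leq Ce^{-c\kappa}$.
\item[(ii)] If two such spaces agree over the chart, then $\|\one_1(\Pi_1-\Pi_2)\one_1\|\leq Ce^{-c\kappa}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a smooth function $\tau_0$ equal to $0$ on $\{|z|\leq1\}$ and to $1$ outside $\{|z|<3/2\}$. Let $\tau=c\kappa\tau_0$ with $0\leq c\leq1$. For $\db$-closed $\alpha$ supported in $\{1\leq|z|\leq2\}$, we can solve $\db u=\alpha$ with
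\[
\|e^{-\tau}u\|\leq C\kappa^{-1}\|e^{-\tau}\alpha\|.
\]
On a domain, this is the H\"ormander--Demailly estimate \cite{De} for the weight $\psi+\Lambda+2\tau$, after gluing $\Lambda$ to $0$. On $X$, apply the same estimate on a Stein Zariski open subset, with the metric $(h^ke^{-\Lambda})^{1-k_0/k}h_0^{k_0}e^{-2\tau}$. Here the fixed integer $k_0$ absorbs the curvature of $K_X$.

For (i) we follow \cite{BC}. Let $f=\Pi g$ with $g=\one_1g$. For small $c>0$, we can write $e^{2\tau}f=F+u$ with $F$ holomorphic and $\|e^{-\tau}u\|\leq\frac12\|e^\tau f\|$. Then
\[
\|e^\tau f\|^2=(F|g)+(u|f)\leq\tfrac32\|e^\tau f\|\|g\|+\tfrac12\|e^\tau f\|^2,
\]
so $\|e^\tau f\|\leq3\|g\|$.

For (ii), let $\chi$ be supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\leq3/2\}$. By (i), $\chi\Pi_1g$ is within $Ce^{-c\kappa}\|g\|$ of a holomorphic element of the second space. Pairing with $g$ gives
\[
\|\Pi_1g\|^2\leq\|\Pi_1g\|\|\Pi_2g\|+Ce^{-c\kappa}\|g\|^2.
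\]
By symmetry, $((\Pi_1-\Pi_2)g|g)=O(e^{-c\kappa})\|g\|^2$. This proves (ii), with a smaller $c$.
\end{proof}

By the Cauchy estimates, these operator bounds give $\mathscr C^r$ bounds for the kernels, at the cost of a power of $k$. Apply (i) to balls of radius $k^{-\varepsilon/2}$, for which $\kappa=k^{\varepsilon/2}$, and apply (ii) to a fixed ball. This proves Theorem~\ref{main}(a). Localization results of the same kind for domains can be found in \cite{HHL}.

\subsection*{Reduction to a polynomial weight}
Let $\tilde\vp$ be the sum of $|z|^{2M}$ and the Taylor polynomial of $\vp$ of degree $2M+1$. Near $0$, the difference $\tilde\vp-\vp$ is psh. So $\tilde\vp$ is psh and of finite type, and the same functions $\Lambda_k$ work for it. By (ii), both kernels at the origin agree up to $O(k^{-\infty})$ with those of the ball of radius $3k^{-\varepsilon/2}$. If $M\varepsilon>1$, then $k(\tilde\vp-\vp)\to0$ on this ball, and the volume density tends to its value $\varrho$ at $p$.

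Testing the finite type condition on discs transverse to $F$ gives $2m(F)\leq(T+2)\ord_F\mathfrak m_0$. Hence, for large $M$, $\vp$ and $\tilde\vp$ have the same numbers $m(F)$ and the same adapted resolutions. Removing pure terms does not change the kernel at the origin.

\emph{In Sections~\ref{s3}--\ref{s5} we may thus assume that $\vp$ is a polynomial without pure terms, psh near the closure of a ball $\Omega$ and of finite type at $0$.} It remains to study the kernel $K_k(0,0)$ of $L^2(\Omega,e^{-k\vp}dV)$.

\section{Resolution of the weight}\label{s3}

Let $(Y,E)$ be a log resolution. Take local coordinates $w$ centered at $y\in\pi^{-1}(0)$ in which $E$ is a union of coordinate hyperplanes. Then $\vp=\sum c_{\alpha\beta}w^\alpha\bar w^\beta$, with $\alpha_j+\beta_j\geq2m_j$ for all $j$. For a nonempty set $J$ of indices with $m_j>0$, let $\vp_J$ be the sum of the terms with $\alpha_J+\beta_J=2m_J$.

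\begin{lemma}\label{mono}
The function $\vp_J$ is psh. In each of its monomials, $\alpha_J$ and $\beta_J$ are positive multiples of $m_J$.
\end{lemma}
\begin{proof}
The function $\vp_J$ is a limit of positive multiples of $\vp$ rescaled in the variables $w_J$, so it is psh. It is $O(|w_J^{m_J}|^2)$, hence bounded on the orbits of the torus $\{e^\zeta:\zeta\in\C^J,\ m_J\cdot\zeta=0\}$. By Liouville's theorem it is constant on them, which gives proportionality. The multiples are positive because $\vp$ has no pure terms.
\end{proof}

Let $J$ consist of all indices with $m_j>0$ at $y$, and let $\nu$ be the primitive integer vector proportional to $m_J$. Then
\begin{equation}\label{Py}
\vp=P_y(w^\nu)+o(|w^m|^2)\qquad\text{as }w\to0,
\end{equation}
where $P_y$ is a homogeneous subharmonic polynomial of one variable without pure terms. Either $P_y=0$, or its means over circles are positive and its degree is even. Call $y$ \emph{good} in the second case. The resolution is adapted exactly when all points over $0$ are good, and then the $m_j$ are integers.

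\begin{proposition}\label{res}
There is an adapted resolution. On it, $m(F)=\ord_F\sum m_jE_j$ for every prime divisor $F$ over $0$.
\end{proposition}
\begin{proof}
Near a good point, the mean of $\vp$ under the rotation of any $w_j$ with $j\in J$ is at least $c|w^m|^2$. Hence the good points form an open subset of $\pi^{-1}(0)$. On a higher resolution, $w^\nu$ becomes a unit times a monomial which vanishes exactly over $0$. So \eqref{Py} shows that all points above a good point are good, and that $m(F)=\ord_Fw^m$ for the divisors $F$ over $0$ through them. This proves the second assertion.

Suppose that every log resolution has a point which is not good. These points form an inverse system of nonempty compact sets, so we can choose a compatible family $(y_Y)$ of them. By resolution of indeterminacy, the union of the local rings $\mathcal O_{Y,y_Y}$ is a valuation ring of $\C(z)$ with residue field $\C$. We can therefore write $\vp=\sum c_{ij}f_i\bar f_j$, with holomorphic polynomials $f_i$ of pairwise distinct valuations.

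On a sufficiently high resolution, $f_i$ is a unit times $w^{\alpha_i}$ at $y=y_Y$, the $\alpha_i$ are distinct, and the vectors $\alpha_i+\alpha_j$ are totally ordered for the product order. Let $\mu$ be the least of these vectors with $c_{ij}\neq0$. Then
\[
\vp=\sum_{\alpha_i+\alpha_j=\mu}c'_{ij}w^{\alpha_i}\bar w^{\alpha_j}+o(|w^\mu|),
\]
and the sum is a nonzero polynomial. If $\mu_l>0$ for a component not contained in $\pi^{-1}(0)$, then $\vp$ vanishes on a curve through $0$, contrary to the finite type condition. Hence $\mu=2m$ and $y$ is good, a contradiction.
\end{proof}

From now on the resolution is adapted. A \emph{logarithmic frame} consists of the fields $w_j\partial_{w_j}$ for the coordinates defining the divisor and $\partial_{w_j}$ for the others. Write $\vp_j=\vp_{\{j\}}$, and let $\rho_j$ be its mean under rotations of $w_j$.

\begin{lemma}\label{rho}
There is a smooth function $\rho\asymp|w^m|^2$ near $\pi^{-1}(0)$ such that, whenever $m_j>0$, both $\vp-\vp_j$ and $\rho-\rho_j$ are $O(|w_j||w^m|^2)$, together with their derivatives in a logarithmic frame.
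\end{lemma}
\begin{proof}
In a chart, keep the monomials of $\vp$ which satisfy $\alpha_j=\beta_j$ for every $j$ with $\alpha_j+\beta_j=2m_j>0$. By Lemma~\ref{mono}, the leading part of their sum along $E_j$ is $\rho_j$. This is an intrinsic function on the normal bundle of $E_j$. The sum is comparable to $|w^m|^2$ because all points are good. Now use a partition of unity.
\end{proof}

Call a function \emph{tame} along a normal crossing divisor if it is locally a convergent series $\sum c_{\mu\nu}w^\mu\bar w^\nu$ of the following form. For each coordinate $w_j$ defining the divisor, the exponents are integers bounded below, and either $\mu_j=\nu_j=0$ or $\mu_j+\nu_j>0$. The other exponents are nonnegative. Tame functions are continuous. Their logarithmic derivatives are $O(\prod|w_j|)$, where $j$ runs over the distinct divisor coordinates that are differentiated. Tameness is preserved by substitutions $w_j=\text{unit}\times\text{monomial}$. By Lemma~\ref{mono}, $\rho_j/|w^m|^2$ is tame.

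\section{The model cones}\label{s4}

\subsection{Construction}
Let $I$ be a set of $b+1$ indices with $A_i=am_i$, and let $Z$ be a connected component of $\bigcap_{i\in I}E_i$. We call $Z$ a \emph{principal stratum}. Let $Z^\circ=Z\setminus\bigcup_{j\notin I}E_j$. After adding general very ample hypersurfaces to $E$, we may assume, for every principal stratum, that $Z^\circ$ is affine. We may also assume that each $E_i$, $i\in I$, is defined near $Z^\circ$ by a rational function $w_i$ whose divisor lies in $E$.

Choose smooth metrics for which the canonical sections $s_j$ of $\mathcal O(E_j)$ satisfy $\ell_j:=-\log|s_j|^2\geq1$ over $\overline\Omega$. For $y\in Z^\circ$, put $\langle y\rangle=\prod_{j\notin I}|s_j(y)|^{-1}$.

Embed an affine neighborhood of $Z^\circ$ in affine space, and split the normal sequence of $Z^\circ$ algebraically. The implicit function theorem gives a holomorphic semialgebraic retraction $y$ onto $Z^\circ$. By the \L ojasiewicz inequality, $(w,y)$ with $w=(w_i)_{i\in I}$ identifies a neighborhood of $Z^\circ$ in $Y$ with a tube $\{|w|<c\langle y\rangle^{-M}\}\subset\C^I\times Z^\circ$. After shrinking the tube, $\ell_j=\ell_j(y)+O(1)$ for $j\notin I$, and any given rational functions regular along $Z^\circ$ are polynomially bounded in $\langle y\rangle$.

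Let $d=\gcd(m_i)_{i\in I}$. Lemma~\ref{mono} and the Cauchy estimates give, with $m=m_I$, $A=A_I$ and a larger $M$,
\begin{equation}\label{tube}
\vp=\Phi(w^{m/d},y)+O(|w||w^m|^2\langle y\rangle^M),\qquad
dz=\bigl(1+O(|w|\langle y\rangle^M)\bigr)\,w^A\frac{dw}w\wedge\Xi_0(y).
\end{equation}
Here $\Xi_0$ is a nowhere vanishing form of top degree on $Z^\circ$. The function $\Phi(u,y)$ is psh and is a homogeneous polynomial of degree $2d$ in $u,\bar u$.

The \emph{model cone} is $\Co_Z=\C^*\times Z^\circ$, with the form $\Xi=u^{ad}\frac{du}u\wedge\Xi_0$ and the measure $e^{-\Phi}|\Xi|^2$. Let $R$ be the mean of $\Phi$ under rotations of $u$. It is psh and circularly homogeneous, so $\log R$ is psh. A nonnegative trigonometric polynomial of bounded degree is dominated by its mean, so $\Lv_\Phi\lesssim\Lv_R$. Also $|\Phi|\lesssim R$.

We have $|\Xi|^2=R^a|du/u|^2\,d\mu_Z$, where the measure $\mu_Z$ on $Z$ has density locally comparable to $\prod_{j\notin I}|w_j|^{2(A_j-am_j-1)}$. By the definition of $b$, $A_j>am_j$ for the $E_j$, $j\notin I$, that meet $Z$. Hence this density lies in $L^{1+\delta}$ for some $\delta>0$.

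Fix $0\leq\chi_0\in\mathscr C_c^\infty(1,2)$, not identically zero. Let $g_Z=\chi_0(R)e^\Phi$, and let $\Pi_Z$ be the Bergman projection of the cone.

\begin{proposition}\label{pos}
$\Pi_Zg_Z\neq0$.
\end{proposition}

\subsection{Flat directions}
Let $Z'\to Z$ be a morphism from a connected projective manifold. Assume that the preimage $Z'^\circ$ of $Z^\circ$ is the complement of a simple normal crossing divisor, and that the pullback of each $E_j$, $j\notin I$, is divisible by $d$. Adjoining roots of local equations and resolving gives such a morphism $Z_1\to Z$ which is surjective and generically finite. A log resolution of any subvariety of $Z_1$ that meets $Z_1^\circ$ is another.

The pullback of $\frac1d\sum_jm_jE_j$ is a line bundle $N'$ on $Z'$. Its local fiber coordinate is $u'=\prod_jw_j^{m_j/d}$, and over $Z'^\circ$ the space $N'\setminus0$ is the pullback of $\Co_Z$. By Lemma~\ref{mono} for the sets $I\cup\{j\}$, the coefficients of $\Phi$ as a polynomial in $u',\bar u'$ are tame. Thus $\Phi$ and $R$ are continuous psh functions on $N'$, and $R>0$ off the zero section.

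Over an open stratum $S$ of $Z'$, including $S=Z'^\circ$, the function $\Phi$ is real-analytic. Near each point it is a finite sum $\sum f_i\bar g_i$, with $f_i,g_i$ rational and regular there. Over $Z'^\circ$ this holds because $\vp$ is a polynomial. Over the other strata it follows by taking constant terms of Laurent series.

\begin{lemma}\label{flat}
Let $D\subset N'|_S\setminus0$ be a germ of complex submanifold on which $\Phi$ is pluriharmonic. Then $D$ lies in a compact irreducible algebraic subvariety of $N'\setminus0$. In particular, $R$ is constant on $D$.
\end{lemma}
\begin{proof}
Let $x_0$ be the base point and $W$ the Zariski closure of $D$. Pluriharmonicity means that
\[
\sum_i(f_i(x)-f_i(x_0))\overline{(g_i(x')-g_i(x_0))}=0
\]
on $D\times D$, hence on $W\times W$. So $\Phi=\Rea H$ on a Zariski open subset $W_0$ of $W$, with $H$ rational.

If $W$ is not relatively compact in $N'$, there is a punctured disc $s\mapsto(u'(s),y(s))$ in $W_0$ such that $y$ extends holomorphically to $0$ and $u'$ has a pole. The coefficients of $\Phi$ are continuous, and that of $|u'|^{2d}$ is positive. So the mean of $\Phi$ over $|s|=r$ tends to $+\infty$ as $r\to0$. The mean of $\Rea H$ is constant, a contradiction. Hence the closure of $W$ is compact, and the psh function $R$ is constant on it.
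\end{proof}

The next lemma is a variant of a result of Diederich and Forn\ae ss \cite{DF}. We write $HV$ for the $(1,0)$ tangent space of a real submanifold $V$.

\begin{lemma}\label{df}
Let $V\subset N'|_S\setminus0$ be a real-analytic submanifold on which $\mathcal N=HV\cap\ker\Lv_\Phi$ has constant rank. Then $\Lv_R$ vanishes on $\mathcal N$.
\end{lemma}
\begin{proof}
Since $\Lv_\Phi\geq0$, the real fields underlying $\mathcal N$ lie in the kernel of the closed form $\partial\db\Phi|_V$. So do their brackets. By Nagano's theorem \cite{Na}, the Lie algebra they generate has a real-analytic integral manifold $M$ through each point. On $M$ the form $\partial\db\Phi$ vanishes, so $HM=\mathcal N$. Thus $M$ is a minimal CR manifold. Locally it is generic in a complex manifold $D$.

Write the closed form $\partial\Phi|_M$ as $dH$. Then $H$ is a real-analytic CR function, so it extends holomorphically to $D$. For a suitable additive constant, $f=\Phi-2\Rea H$ is psh on $D$ and vanishes to second order along $M$. By the Hopf lemma, $f$ vanishes on all small $\mathscr C^1$ analytic discs attached to $M$. By Tumanov's theorem \cite{Tu}, such discs fill an open subset of $D$, since $M$ is generic and minimal. Hence $f\equiv0$, and Lemma~\ref{flat} applies to $D$.
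\end{proof}

Let $Q=\Lv_R/R=\Lv_{\log R}+|\partial\log R|^2$. Let $\omega_c$ be a conic K\"ahler metric on $Z'^\circ$, that is, one locally comparable to $\sum|w_j|^{-3/2}|dw_j|^2+\sum|dw_l|^2$. Here $j$ runs over the divisor coordinates of $Z'$ and $l$ over the others. The passage from a stratification to bounded weights in the next lemma is modeled on \cite{Ca84}.

\begin{lemma}\label{bump}
For all $B\geq1$ and $0<\epsilon<1$, there are $K>0$ and a $\mathscr C^2$ function $\Lambda$ on $N'\setminus0$, invariant under positive dilations, such that over $Z'^\circ$
\[
K\Lv_\Phi/R+\Lv_\Lambda+\epsilon\omega_c\geq BQ .
\]
\end{lemma}
\begin{proof}
By induction on the dimension, each $N'|_S\setminus0$ is covered by countably many dilation-invariant submanifolds $V$ as in Lemma~\ref{df}. Extend their local defining functions to smooth dilation-invariant real functions $f_1,f_2,\dots$ on $N'\setminus0$. These functions have the following property:
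\begin{quote}
$(*)$ If $\xi$ is a $(1,0)$ vector tangent to $N'|_S$ at $x$, $\Lv_\Phi(\xi)=0$, and $\xi f_l=0$ whenever $f_l(x)=0$, then $Q(\xi)=0$.
\end{quote}
The metric $\tilde\omega=\omega_c+Q$ is locally comparable to $\omega_c+|du'/u'|^2$. For $0<\delta<1$, set $\Lambda_\delta=\sum_lc_l(f_l^2+\delta^2)^{3/4}$. If the constants $c_l>0$ are small enough, independently of $\delta$, differentiation gives
\[
\Lv_{\Lambda_\delta}\geq\tfrac34\sum_lc_l(f_l^2+\delta^2)^{-1/4}|\partial f_l|^2-\tfrac\epsilon2\tilde\omega .
\]
It suffices to show that $\delta^{-1}\Lv_\Phi/R+\Lv_{\Lambda_\delta}+\epsilon\tilde\omega\geq(B+1)Q$ for some $\delta$. Otherwise, for a sequence $\delta\to0$, there are $\tilde\omega$-unit vectors $\xi_\delta$ at points of $\{R=1\}$ with
\[
\delta^{-1}\Lv_\Phi(\xi_\delta)+\tfrac34\sum_lc_l(f_l^2+\delta^2)^{-1/4}|\xi_\delta f_l|^2+\tfrac\epsilon2\leq(B+1)Q(\xi_\delta)\leq B+1 .
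\]
Along a subsequence, the base points converge to a point $x$ over some stratum $S$. The components of $\xi_\delta$ normal to $S$ are $O(|w_j|^{3/4})$, so we may assume that $\xi_\delta\to\xi$ with $\xi$ tangent to $N'|_S$. By tameness, these normal components contribute $o(1)$ to $\Lv_\Phi(\xi_\delta)$ and to $Q(\xi_\delta)$. Thus $\xi$ satisfies the hypotheses of $(*)$, while $Q(\xi)\geq\epsilon/(2B+2)$. This is a contradiction.
\end{proof}

The error $\epsilon\omega_c$ can be absorbed when $N'^{-1}$ is big. To reach that case we divide out the flat directions. Write $\Phi=\sum c_{ij}\sigma_i\bar\sigma_j$ on $\Co_Z$, with linearly independent regular functions $\sigma_i$ and an invertible Hermitian matrix $(c_{ij})$. The span of the $\sigma_i$ is invariant under dilations, so we may take them homogeneous in $u$. Then $\Phi$ and $R$ both factor through $\sigma=(\sigma_i)$.

\begin{lemma}\label{big}
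We can choose $Z'$ so that $N'^{-1}$ is big and $\sigma$ maps the cone over $Z'^\circ$ dominantly and generically finitely to the Zariski closure of $\sigma(\Co_Z)$.
\end{lemma}
\begin{proof}
Work first on the line bundle $N_1$ over $Z_1$. Its compact irreducible curves form countably many algebraic families, and $\Phi$ is constant on each curve. Consider a family which dominates $N_1$, and let $\xi$ be a local holomorphic field on its total space, tangent to the curves. Then $\sum c_{ij}(\xi\sigma_i)\bar\sigma_j=0$. The $\sigma_j$ remain linearly independent on the total space, so $\xi\sigma_i=0$ for all $i$. Therefore $\sigma$ is constant, where defined, on every compact irreducible curve through a very general point $x$. The same then holds for every compact irreducible subvariety through $x$.

Choose such an $x$ at which $\Lv_R$ and $d\sigma$ have maximal rank. The kernel of $\Lv_R$ defines a foliation near $x$ by complex manifolds. On the leaves $\Phi$ is pluriharmonic, because $\Lv_\Phi\lesssim\Lv_R$. By Lemma~\ref{flat}, $\ker\Lv_R\subset\ker d\sigma$ at $x$.

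The fiber direction is not in $\ker d\sigma$. So there is a subvariety of $Z_1$ whose cone is smooth at $x$, with tangent space complementary to $\ker d\sigma$. Let $Z'$ be a log resolution of it. The continuous metric on $N'^{-1}$ defined by $R$ is semipositive, and it is strictly positive near the image of $x$. Hence $N'^{-1}$ is nef with positive top self-intersection, and so it is big.
\end{proof}

\subsection{Proof of Proposition \ref{pos}}
Take $Z'$ as in Lemma~\ref{big}, and put $G=\log R$. By Kodaira's lemma, the curvature $\Lv_G$ becomes a K\"ahler current after adding the Levi form of a bounded above quasi-psh function on $Z'$. Add to this function a small multiple of $\sum|s'_j|^{1/2}$, where the $s_j'$ define the boundary divisors. We obtain $\vartheta\leq0$ on $Z'$ with $\Lv_{G+\vartheta}\geq\omega_c$ over $Z'^\circ$, for some conic metric $\omega_c$.

Apply Lemma~\ref{bump} with $B=a+3$ and an $\epsilon$ to be fixed below. Let $s_0=\log K$. Choose $s_1>s_0$ and a smooth function $\tau$ with $|\tau'|,|\tau''|\leq B$ such that $\tau<-\sup|\Lambda|$ near $s_0$, $\tau>\sup|\Lambda|$ near $s_1$, and $\tau'=-B$ near $+\infty$. On $\{G\geq s_0\}$, the Levi form of $\Phi+\Lambda+\tau(G)$ is at least $-\epsilon\omega_c$. Hence
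\[
\psi'=\Phi+\epsilon(G+\vartheta)+
\begin{cases}0,&G\leq s_0,\\ \max(0,\Lambda+\tau(G)),&s_0\leq G\leq s_1,\\ \Lambda+\tau(G),&G\geq s_1\end{cases}
\]
is psh on the cone over $Z'^\circ$.

Over a $\C^*$-invariant dense Zariski open subset of the image of $\sigma$, this cone is a finite unramified cover. For $x\in\Co_Z$ lying over that subset, let $\psi(x)$ and $\vartheta^*(x)$ be the maxima of $\psi'$ and $\vartheta$ over the points $x'$ with $\sigma(x')=\sigma(x)$. Then
\[
\psi\leq\Phi-(a+2)\log^+R+C,\qquad\text{and}\qquad\psi\geq\epsilon\vartheta^*-C\ \text{ on }\{1\leq R\leq2\}.
\]
In particular, $\psi$ extends to a psh function on $\Co_Z$.

The function $\vartheta^*\leq0$ is independent of $u$ and of $\epsilon$, and $\vartheta^*+\log R$ is psh. Locally on $Z$, therefore, $\vartheta^*$ differs from a psh function by a bounded function. By Skoda's integrability theorem and H\"older's inequality, we can fix $\epsilon$ so that $e^{-\epsilon\vartheta^*}\in L^1(\mu_Z)$.

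Let $\chi_1=1$ on $[0,1]$ and $\chi_1=0$ on $[2,\infty)$. On the Stein manifold $\Co_Z$, solve $\db f=\db\chi_1(R)$ with the weight
\[
W=\psi+(a+1)\log R+\log(1+R).
\]
The last term bounds the norm of $\db\chi_1(R)$ with respect to $\Lv_W$. So $\int|f|^2e^{-W}|\Xi|^2<\infty$ by \cite{De}. Since $W\leq\Phi+C$, the holomorphic function $F=\chi_1(R)-f$ lies in $L^2(e^{-\Phi}|\Xi|^2)$. The singularity of $W$ at $u=0$ forces the Laurent coefficient of $u^0$ in $f|_{\{R<1\}}$ to vanish. The corresponding coefficient of $F$ is thus $1$, and $(F|g_Z)=\int\chi_0(R)|\Xi|^2>0$.\qed

\section{Leading asymptotics: Proof of Theorem \ref{main}(b)}\label{s5}

\subsection{The Bochner formula}
Let $M$ be a complete K\"ahler manifold with a measure $\nu=e^{-\psi}|\Xi|^2$, where $\psi$ is smooth and psh and $\Xi$ vanishes nowhere. For a $(1,0)$ vector field $\xi$, define $\dv\xi$ by $(\dv\xi|f)=-\int\xi(\bar f)\,d\nu$ for all test functions $f$. If $\xi$ has compact support, integration by parts gives
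\begin{equation}\label{boch}
(\dv\xi|\dv\xi')=\int\Bigl(\Lv_\psi(\xi,\xi')+\sum_{j,l}\db_j\xi^l\,\overline{\db_l\xi'^j}\Bigr)d\nu .
\end{equation}
Set $e(\xi)=\Lv_\psi(\xi)+|\db\xi|^2$ and $\En(\xi)=\int e(\xi)\,d\nu$. Then $\|\dv\xi\|^2\leq\En(\xi)$. The next two facts are standard; see \cite{Be}.

\begin{lemma}\label{dual}
\textup{(i)} If $f\in L^2(\nu)$ is orthogonal to the holomorphic functions in $L^2(\nu)$, there are compactly supported fields $\xi_i$ with $\dv\xi_i\to f$ and $\En(\xi_i)\to\|f\|^2$.

\textup{(ii)} If $0\leq\Lambda\leq1$ is smooth and psh, then $\int\Lv_\Lambda(\xi)\,d\nu\leq C\En(\xi)$ for compactly supported $\xi$, with an absolute constant $C$.
\end{lemma}
\begin{proof}
(i) Associate to $\xi$ the form $\alpha$ obtained by wedging $\iota_\xi\Xi$ with the K\"ahler form. Up to normalizing constants, $\db^*\alpha=(\dv\xi)\Xi$, and the Bochner--Kodaira identity reads $\En(\xi)=\|\db\alpha\|^2+\|\db^*\alpha\|^2$. The form $f\Xi$ is a limit of forms $\db^*\alpha$ with $\db\alpha=0$. By completeness, smooth compactly supported forms are dense for the graph norm.

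(ii) Apply \eqref{boch} with the weight $\psi+\Lambda'$, where $\Lambda'=e^{\Lambda-3}$. The divergence becomes $\dv\xi-\xi\Lambda'$. The extra term is absorbed, since $|\xi\Lambda'|^2\leq e^{-2}\Lv_{\Lambda'}(\xi)$.
\end{proof}

Put $t=\log k$. We apply the lemma on $M=\pi^{-1}(\Omega)\setminus E$, with
\[
\mu_k=k^at^{-b}dV,\qquad\nu_k=e^{-k\vp}\mu_k .
\]
Holomorphic functions in $L^2(\nu_k)$ extend to $\Omega$. Let $\omega_Y$ be a K\"ahler form on $Y$, and let $\omega_\Omega$ be a complete K\"ahler metric on $\Omega$. For a large constant $C$, we use the complete K\"ahler metric
\[
\omega_k=C\omega_Y-\sum_j\Lv_{\log\ell_j}+\pi^*\omega_\Omega+\Lv_{\Upsilon(G_k)},\qquad
G_k=t-\sum_jm_j\ell_j,\quad\Upsilon'=\tfrac\pi2+\arctan .
\]
Near $\pi^{-1}(0)$, it is uniformly comparable to $\omega_Y+\sum\ell_j^{-2}|\partial\ell_j|^2+(1+G_k^2)^{-1}|\partial G_k|^2$.

Let $\omega_{\log}=\omega_Y+\sum|\partial\ell_j|^2$. For compactly supported $\xi$,
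\begin{equation}\label{hardy}
\int_{\{\max\ell_j\leq4t\}}|\xi|^2_{\log}\,d\nu_k\lesssim t^2\En(\xi).
\end{equation}
Indeed, some effective exceptional divisor $\sum e_jE_j$ is relatively anti-ample. So there is a negative function $\vartheta=-\sum e_j\ell_j+(\text{smooth})$ with $\Lv_\vartheta\geq\omega_Y$. For large $C$, the functions $\vartheta_j=C\vartheta-\ell_j$ are psh as well. Apply Lemma~\ref{dual}(ii) to $e^{\vartheta/t}$ and to the $e^{\vartheta_j/t}$.

\subsection{An estimate at unit scale}
Let $g_k=\chi_0(k\rho)e^{k\vp}$. It is supported in the shell $\mathcal S_k=\{1\leq k\rho\leq2\}$, on which $k\vp$ is bounded. The following bound is much stronger than the one given by \eqref{hardy}.

\begin{proposition}\label{unit}
For compactly supported $\xi$, we have $\int_{\{\max\ell_j\leq3t\}}|\xi g_k|^2d\nu_k\lesssim\En(\xi)$.
\end{proposition}

\begin{lemma}\label{one}
Let $H(s)=\sum_{\alpha+\beta=2m}H_{\alpha\beta}s^\alpha\bar s^\beta$, with $\alpha,\beta\geq0$, be a semipositive Hermitian form depending on $s\in\C^*$. Let $Q=H_{mm}$, and let $\mathcal A'\Subset\mathcal A\Subset\C^*$ be annuli. For every smooth vector-valued function $\xi$,
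\[
\int_{\mathcal A'}Q(\xi)\leq C\int_{\mathcal A}\bigl(H(s)(\xi)+Q(\partial_{\bar s}\xi)\bigr),
\]
where $C$ depends only on $m$ and the annuli.
\end{lemma}
\begin{proof}
The mean of $H$ over the unit circle is $Q$, so $H\lesssim Q$ on $\mathcal A$. Passing to the quotient by $\ker Q$, we may assume that $Q$ is the identity matrix. Subtracting the Cauchy transform of $\partial_{\bar s}\xi$, we may assume that $\xi$ is holomorphic. Then $f=H\xi=\sum_\beta\bar s^\beta f_\beta$, with $f_\beta$ holomorphic and $f_m=s^m\xi$. Since $\partial_{\bar s}^{2m+1}f=0$, interior elliptic estimates bound all derivatives of $f$ on $\mathcal A'$ by $\|f\|_{L^2(\mathcal A)}$. They therefore bound each $f_\beta$. Finally, $|f|^2\lesssim H(s)(\xi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unit}]
Cover $\pi^{-1}(0)$ by finitely many charts. At each point of $\mathcal S_k$, some coordinate with $m_j>0$, say $w_1$, is $O(k^{-\eta})$ for a fixed $\eta>0$. Freeze the other coordinates, and write $w_1=rs$, where $r>0$ is chosen so that $k|w^m|^2=|s|^{2m_1}$. The shell meets this line inside a fixed annulus $\mathcal A'$. Fix $\mathcal A\Supset\mathcal A'$.

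Let $H(s)$ be the Levi form of $k\vp_1$ in the logarithmic frame. It has the form required in Lemma~\ref{one}, and $Q$ is the Levi form of $k\rho_1$ at $s=1$. By Lemma~\ref{rho}, $\Lv_{k\vp}=H+O(k^{-\eta})\omega_{\log}$ on $\mathcal A$. Since $\rho_1/|w^m|^2$ is tame,
\[
Q\lesssim\Bigl|\sum_jm_j\frac{dw_j}{w_j}\Bigr|^2+\omega_Y+\sum_j|w_j|\Bigl|\frac{dw_j}{w_j}\Bigr|^2\lesssim\omega_k ,
\]
where the sums run over the divisor coordinates. Also $|w_1\partial_{w_1}|_{\omega_k}\lesssim1$ on $\mathcal A$. Hence $Q(\partial_{\bar s}\xi)\lesssim|\db\xi|^2_{\omega_k}$.

Next, split $k\vp_1=\sum\phi_\beta$ according to the degree $\beta\geq1$ in $\bar w_1$, so that $\phi_{m_1}=k\rho_1$. For a vector $\xi$ with constant coefficients,
\[
\sum_\beta\beta\,\xi\phi_\beta=H(s)(\xi,w_1\partial_{w_1})=O(Q(\xi)^{1/2})
\]
by the Cauchy--Schwarz inequality. Taking Fourier coefficients in $\arg s$ gives $|\xi\phi_\beta|^2\lesssim Q(\xi)$ for each $\beta$. By Lemma~\ref{rho}, $|\xi g_k|^2\lesssim Q(\xi)+k^{-\eta}|\xi|^2_{\log}$. Lemma~\ref{one} now yields
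\[
\int_{\mathcal A'}|\xi g_k|^2\lesssim\int_{\mathcal A}\bigl(e(\xi)+k^{-\eta}|\xi|^2_{\log}\bigr).
\]
The density of $\nu_k$ varies by a bounded factor on $\mathcal A$. Integrate over the other coordinates and use \eqref{hardy}.
\end{proof}

\subsection{The necks}
Let $Z$ be a principal stratum. Complete $w^{m/d}$ to a basis $(w^{m/d},v_1,\dots,v_b)$ of the group of Laurent monomials in $(w_i)_{i\in I}$. Put
\[
u=k^{1/(2d)}w^{m/d},\qquad x_l=-t^{-1}\log|v_l|^2 .
\]
When $|u|=1$, the conditions $|w_i|<1$ define an open simplex $\Sigma_Z$ in the variable $x\in\mathbb R^b$, independent of $k$. It is a point if $b=0$. Let $|\Sigma_Z|$ be $\pi^b$ times its volume, which is its mass for $t^{-b}|dv/v|^2$.

Given $\chi_Z\in\mathscr C_c^\infty(\Sigma_Z,[0,1])$ and a small $\eta>0$, define the \emph{neck}
\[
\mathcal N_Z=\{x\in\supp\chi_Z,\ \ |\log|u||\leq\eta t,\ \ \ell_j\leq\eta t\text{ for }j\notin I\}
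\]
inside the tube. On it, $|w|\leq k^{-c}$ with $c>0$ independent of $\eta$. So for small $\eta$ and large $k$, the necks are disjoint compact subsets of $M\cap\{\max\ell_j\leq2t\}$. By \eqref{tube}, on $\mathcal N_Z$ we have
\begin{equation}\label{neck}
k\vp=\Phi(u,y)+O(k^{-\eta}),\qquad\mu_k=(1+O(k^{-\eta}))\,|\Xi|^2\otimes t^{-b}|dv/v|^2 .
\end{equation}
For $(u,y)$ in a compact subset of $\Co_Z$, these estimates can be differentiated in $(u,y)$, and $k\rho\to R$ uniformly.

Let $\omega_Z$ be the sum of $\bigl(C\omega_Y-\sum_{j\notin I}\Lv_{\log\ell_j}\bigr)|_{Z^\circ}$ and $\Lv_{\Upsilon(G_Z)}$, where $G_Z(u,y)=\lim G_k$. This is a complete K\"ahler metric on $\Co_Z$. In the formula for $\omega_k$, the terms with $j\in I$ equal $\ell_j^{-2}|\partial\ell_j|^2+O(t^{-1})\omega_Y$. The other terms add up to $\omega_Z+O(k^{-\eta})\omega_{\log}$, and $\omega_{\log}\lesssim t^2\omega_k$. Hence, on the part of the neck over a compact subset of $\Co_Z$,
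\begin{equation}\label{metric}
\omega_k\geq(1-o(1))\,\omega_Z,\qquad\omega_k|_{\{v=\mathrm{const}\}}\leq(1+o(1))\,\omega_Z .
\end{equation}

\begin{lemma}\label{tight}
The mass $\mu_k(\mathcal S_k)$ is bounded. For each $\epsilon>0$, there are compact subsets of the $\Sigma_Z$ and the $\Co_Z$ such that, for large $k$, the corresponding parts of the necks contain all of $\mathcal S_k$ except a set of mass at most $\epsilon$.
\end{lemma}
\begin{proof}
Work in a chart, with polar coordinates for the divisor variables. The shell is contained in $\{\sum m_j\ell_j=t+O(1)\}$. There $\mu_k$ is comparable to $t^{-b}\exp(-\sum(A_j-am_j)\ell_j)\prod d\ell_j$ times a bounded measure in the remaining variables. The variables with $A_j>am_j$ thus have exponential tails. The other variables, say $r$ of them, range over a bounded neighborhood of a simplex of dimension $r-1$ and size $O(t)$. Charts with $r\leq b$ contribute $o(1)$. In charts with $r=b+1$, the mass within distance $\delta t$ of the boundary of the simplex is $O(\delta)+o(1)$.
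\end{proof}

It follows that
\begin{equation}\label{gk}
\|g_k\|^2\to\sum_Z|\Sigma_Z|\,\|g_Z\|^2,\qquad\|g_k-g_Z\|_{L^2(\mathcal N_Z,\nu_k)}\to0 .
\end{equation}

\subsection{Convergence of the projections}
Let $\Pi_k$ be the Bergman projection of $L^2(\nu_k)$. Set $g_k^\perp=g_k-\Pi_kg_k$ and $g_Z^\perp=g_Z-\Pi_Zg_Z$.

\begin{proposition}\label{conv}
We have $\|g_k^\perp\|^2\to\mathcal U:=\sum_Z|\Sigma_Z|\,\|g_Z^\perp\|^2$.
\end{proposition}
\begin{proof}
We regard functions and vector fields on $\Co_Z$ as objects on the neck which are independent of $v$ and have no $v$-components. If $\xi_Z$ is a compactly supported field on $\Co_Z$, its divergence on the neck converges uniformly to its divergence $\dv_Z\xi_Z$ on the cone, by \eqref{neck}.

\emph{Lower bound.} Let $\xi=\sum\chi_Z\xi_Z$. Then $\dv\xi=\sum\chi_Z\dv\xi_Z$, and $|(\dv\xi|g_k)|\leq\|\dv\xi\|\|g_k^\perp\|$. Let $k\to\infty$. Then let $\chi_Z\uparrow1$ and $\dv_Z\xi_Z\to g_Z^\perp$, using Lemma~\ref{dual}(i). This gives $\liminf\|g_k^\perp\|^2\geq\mathcal U$.

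\emph{Upper bound.} By Lemma~\ref{dual}(i), choose compactly supported fields $\xi=\xi_k$ on $M$ with
\[
\|g_k^\perp\|^2=(\dv\xi|g_k)+o(1),\qquad\En(\xi)=\|g_k^\perp\|^2+o(1)=O(1).
\]
Let $\zeta_0$ be a product of fixed cut-off functions of the $\ell_j/t$, equal to $1$ where $\max\ell_j\leq2t$ and to $0$ where $\max\ell_j\geq3t$. Let $\zeta_Z$ be the product of $\chi_Z(x)$ with fixed cut-off functions of $t^{-1}\log|u|$ and of the $\ell_j/t$, $j\notin I$. We take these equal to $1$ near $0$ and such that $\zeta_Z$ is supported in $\mathcal N_Z$. All these functions have gradient $O(1/t)$ for $\omega_{\log}$. By \eqref{hardy}, $\dv(\zeta_0\xi)$ and $\dv(\zeta_Z\xi)$ are bounded in $L^2$, the latter by a constant $C_\chi$ depending on the cut-off functions.

Fix $\epsilon>0$. By Lemma~\ref{tight}, we can choose the $\chi_Z$ so that $\sum\zeta_Z=1$ on $\mathcal S_k$ outside a set of mass at most $\epsilon^2$. The mass of $\mathcal S_k\cap\{\zeta_0\neq1\}$ tends to $0$, so $(\dv((1-\zeta_0)\xi)|g_k)\to0$. By Proposition~\ref{unit},
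\[
\Bigl|\Bigl(\dv\bigl((\zeta_0-\textstyle\sum\zeta_Z)\xi\bigr)\Big|g_k\Bigr)\Bigr|
=\Bigl|\displaystyle\int(\zeta_0-\textstyle\sum\zeta_Z)\,\xi g_k\,d\nu_k\Bigr|\leq C\epsilon ,
\]
where $C$ does not depend on the $\chi_Z$.

In the remaining terms $(\dv(\zeta_Z\xi)|g_k)$, we may replace $g_k$ by $g_Z$ by \eqref{gk}. We may then replace $g_Z$ by $g_Z^\perp$, because $\Pi_Zg_Z$ is holomorphic on the neck. Choose a compactly supported $\xi_Z$ on $(\Co_Z,\omega_Z)$ with $\|\dv_Z\xi_Z-g_Z^\perp\|\leq\epsilon/C_\chi$ and $\En(\xi_Z)\leq\|g_Z^\perp\|^2+\epsilon$. We obtain
\[
\|g_k^\perp\|^2\leq\sum_Z\bigl|(\dv(\zeta_Z\xi)|\dv\xi_Z)\bigr|+C\epsilon+o(1).
\]

Now apply \eqref{boch} in the coordinates $(u,y,v)$. The field $\xi_Z$ has no $v$-components and does not depend on $v$. So only the indices $j,l$ of the variables $(u,y)$ occur in the sum. On the support of $\xi_Z$, the function $\zeta_Z$ equals $\chi_Z(x)$, which depends only on $v$. Hence no derivative falls on $\zeta_Z$, and
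\[
(\dv(\zeta_Z\xi)|\dv\xi_Z)=\int_{\mathcal N_Z}\chi_Z\Bigl(\Lv_{k\vp}(\xi,\xi_Z)+\sum_{j,l\in(u,y)}\db_j\xi^l\,\overline{\db_l\xi_Z^j}\Bigr)d\nu_k .
\]
By \eqref{metric}, the $(u,y)$-block of $\db\xi$ has $\omega_Z$-norm at most $(1+o(1))|\db\xi|_{\omega_k}$. By the Cauchy--Schwarz inequality, the integral is therefore bounded in modulus by
\[
\Bigl(\int_{\mathcal N_Z}e(\xi)\,d\nu_k\Bigr)^{1/2}\bigl(|\Sigma_Z|\,\En(\xi_Z)+o(1)\bigr)^{1/2}.
\]
The necks are disjoint, so summing over $Z$ gives
\[
\|g_k^\perp\|^2\leq\|g_k^\perp\|\,(\mathcal U+C\epsilon)^{1/2}+C\epsilon+o(1).
\]
Let $k\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Put
\[
\mathcal V=\sum_Z|\Sigma_Z|\int_{\Co_Z}\chi_0(R)|\Xi|^2,\qquad\mathcal W=\sum_Z|\Sigma_Z|\,\|\Pi_Zg_Z\|^2 .
\]
By \eqref{gk} and Proposition~\ref{conv}, $\|\Pi_kg_k\|^2\to\mathcal W$. By Proposition~\ref{pos}, $\mathcal W>0$.

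Let $f$ be holomorphic on $\Omega$ with $\|f\|\leq1$. Then $(f|g_k)=\int f\chi_0(k\rho)\,d\mu_k$. Restrict this integral to the parts of the necks given by Lemma~\ref{tight}, chosen invariant under rotations of $u$. Replace $k\rho$ by $R$, and $\mu_k$ by the product measure in \eqref{neck}. The total error is $O(\epsilon^{1/2})+o(1)$. The resulting measure is invariant under rotations of each $w_i$, and $f=f(0)$ on $\{w=0\}$. By the mean value property, the new integral is $f(0)(\mathcal V+O(\epsilon))$.

Thus $(f|g_k)=\mathcal Vf(0)+o(1)$, uniformly in $f$. Taking the supremum over $f$ gives $k^{-a}t^bK_k(0,0)\to\mathcal W/\mathcal V^2$. By the reduction in Section~\ref{s2}, (b) holds with
\begin{equation}\label{const}
c=\frac{\mathcal W}{\varrho\,\mathcal V^2},\qquad\varrho=\frac{dV_\omega}{dV}(p).
\end{equation}
\end{proof}

\section{Full asymptotic expansion: Proof of Theorem \ref{main}(c)}\label{s6}

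We return to the original smooth weight. The polynomial $P$ is psh, being the limit of $k\vp\circ S_k$. By openness and homogeneity, it is of finite type at every point. Apply Lemma~\ref{catlin} to $P$ on $\{\frac12\leq|z|\leq3\}$.

Let $\Pi$ and $K$ be the Bergman projection and the reproducing kernel of $L^2(\C^n,\varrho e^{-P}dV)$. For large $T$, Lemma~\ref{loc} applies to $\Pi$ in the coordinates $S_Tz$, with $\kappa=T^\varepsilon$. This has two consequences.

First, by (i) at dyadic values of $T$, $\Pi$ acts continuously on the space $\mathscr S$ of functions $f$ with $(1+|z|)^Nf\in L^2$ for all $N$. In particular, $K(\cdot,w)\in\mathscr S$, locally uniformly in $w$.

Second, by (ii), $K(0,0)$ differs by $O(e^{-cT^\varepsilon})$ from the kernel of the domain $\{|S_Tz|<3\}$ at $0$. After rescaling, the Ohsawa--Takegoshi theorem for a point bounds the latter from below by $cT^{-2\sum\lambda_j}$. Hence $K(0,0)>0$.

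Now let $T=k^\eta$ with $\eta>0$ small. On $\{|z|\leq3\}$, we have $k\vp\circ S_{k/T}-TP\to0$ in $\mathscr C^2$. So Lemma~\ref{loc} applies on $X$ in these coordinates, with $\kappa\asymp k^{\eta\varepsilon}$. Part (i), with $\eta$ small compared with $\delta$, gives the off-diagonal decay.

Define $V_k$ on $\{|S_Tz|<3\}$ by
\[
k^{2\sum\lambda_j}S_k^*(e^{-k\vp}dV_\omega)=V_k\,\varrho e^{-P}dV,
\]
and set $V_k=1$ elsewhere. Then $V_k\to1$ uniformly. By part (ii), the rescaled reproducing kernel of $L^k$ agrees on compact sets, up to $O(k^{-\infty})$, with the kernel $\tilde K_k$ of $L^2(\C^n,V_k\varrho e^{-P}dV)$.

By Taylor's formula, there are real polynomials $Q_j$ such that, for every $N$,
\[
V_k=1+\sum_{j=1}^Nk^{-j/q}Q_j+O\bigl(k^{-(N+1)/q}(1+|z|)^{M_N}\bigr)\quad\text{on }\C^n .
\]
Outside $\{|S_Tz|<3\}$ this holds because $|z|$ exceeds a fixed positive power of $k$. Define $F_j\in\mathscr S$ by
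\[
F_0=K(\cdot,w),\qquad F_j=-\Pi\sum_{i=1}^jQ_iF_{j-i},
\]
and let $F=\sum_{j\leq N}k^{-j/q}F_j$. For every holomorphic $f\in L^2$,
\[
\int f\,\bar F\,V_k\,\varrho e^{-P}dV=f(w)+O(k^{-(N+1)/q})\|f\|.
\]
Hence $\tilde K_k(\cdot,w)=F+O(k^{-(N+1)/q})$ in $L^2$, locally uniformly in $w$. All terms are holomorphic in $z$ and $\bar w$, so the estimate holds locally in every $\mathscr C^r$ norm. Multiplying by the expansion of $e^{-k(\vp(S_kz)+\vp(S_kw))/2}$ completes the proof.\qed

\begin{thebibliography}{CKN}
\bibitem[Be]{Be} B. Berndtsson, \emph{An introduction to things $\bar\partial$}, IAS/Park City Math. Ser. 17 (2010).
\bibitem[BC]{BC} B. Berndtsson, P. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000).
\bibitem[BS]{BS} G. Bharali, B. Stens\o nes, \emph{Plurisubharmonic polynomials and bumping}, arXiv:0709.3993.
\bibitem[BSY]{BSY} H. Boas, E. Straube, J. Yu, \emph{Boundary limits of the Bergman kernel and metric}, Michigan Math. J. 42 (1995).
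\bibitem[Ca84]{Ca84} D. Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984).
\bibitem[Ca87]{Ca87} D. Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987).
\bibitem[Ca99]{Ca99} D. Catlin, \emph{The Bergman kernel and a theorem of Tian}, in Analysis and Geometry in Several Complex Variables, Birkh\"auser, 1999.
\bibitem[CL]{CL} B.-Y. Chen, H. Lee, \emph{Bergman kernel and complex singularity exponent}, arXiv:0911.4169.
\bibitem[Ch]{Ch} Y.-L. Chiang, \emph{Bergman kernel asymptotics for semipositive line bundles near curvature-degenerate points}, arXiv:2609.24869.
\bibitem[CKN]{CKN} K. Cho, J. Kamimoto, T. Nose, \emph{Asymptotics of the Bergman function for semipositive holomorphic line bundles}, Kyushu J. Math. 65 (2011).
\bibitem[CT]{CT} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).
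\bibitem[DA]{DA} J. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982).
\bibitem[De]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[DF]{DF} K. Diederich, J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).
\bibitem[Ha]{Ha} F. Haslinger, \emph{Bergman and Hardy spaces on model domains}, Illinois J. Math. 42 (1998).
\bibitem[He]{He} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983).
\bibitem[HHL]{HHL} C.-Y. Hsiao, X. Huang, X. Li, \emph{Localization of Bergman kernels and the Cheng--Yau conjecture on real analytic pseudoconvex domains}, arXiv:2604.05542.
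\bibitem[HM]{HM} C.-Y. Hsiao, G. Marinescu, \emph{Asymptotics of spectral function of lower energy forms and Bergman kernel of semi-positive and big line bundles}, Comm. Anal. Geom. 22 (2014).
\bibitem[HS]{HS} C.-Y. Hsiao, N. Savale, \emph{Bergman--Szeg\H o kernel asymptotics in weakly pseudoconvex finite type cases}, arXiv:2009.07159.
\bibitem[Ka]{Ka} J. Kamimoto, \emph{Newton polyhedra and the Bergman kernel}, Math. Z. 246 (2004).
\bibitem[Ki]{Ki} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem[MS]{MS} G. Marinescu, N. Savale, \emph{Bochner Laplacian and Bergman kernel expansion of semipositive line bundles on a Riemann surface}, Math. Ann. 389 (2024).
\bibitem[Na]{Na} T. Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966).
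\bibitem[Ti]{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).
\bibitem[Tu]{Tu} A. Tumanov, \emph{Extension of CR functions into a wedge from a manifold of finite type}, Mat. Sb. 136 (1988).
\bibitem[Ze]{Ze} S. Zelditch, \emph{Szeg\H o kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998).
\end{thebibliography}
\end{document}
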